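# Bernstein's inequality and faithfulness for mod $p$ representations of $p$-adic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Bernstein's inequality for mod $p$ Iwasawa algebras. For an absolutely simple group over a $p$-adic field $F$, every infinite-dimensional admissible representation in characteristic $p$ has Gelfand–Kirillov dimension at least $[F:\mathbb Q_p](h^\vee-1)$, where $h^\vee$ is the dual Coxeter number. We also prove that every nonzero two-sided ideal in the Iwasawa algebra of a uniform group with simple Lie algebra has finite codimension. There are no hypotheses on $p$, on ramification, or on splitness.

## 1. Introduction

The mod $p$ local Langlands program asks for an understanding of the admissible representations of a $p$-adic reductive group over a field $k$ of characteristic $p$. Herzig's Satake morphism and its derived versions, constructed by Kozioł and Pépin [KP], study these representations by comparison with parabolic induction. Supersingular representations lie beyond such comparisons. For a general group it has not even been known how large they must be.

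We prove two theorems that apply to all representations, supersingular or not. As in [KP], we linearize a pro-$p$ group and work with Koszul complexes, but we do not use Lazard's graded ring for the linearization. The proofs are independent of [KP].

### Results

Let $G$ be a compact $p$-adic Lie group with semisimple Lie algebra $\mathfrak g\ne0$ of dimension $d$ over $\mathbb Q_p$. Write $\mathfrak g=\prod\mathfrak g_i$, where $\mathfrak g_i$ is absolutely simple over a finite extension $F_i$ of $\mathbb Q_p$ and has dual Coxeter number $h_i^\vee$. Put
$$r=r(\mathfrak g)=\min_i\,[F_i:\mathbb Q_p]\,(h_i^\vee-1).$$
Over an algebraically closed field of characteristic zero, $2h^\vee-2$ is the least dimension of a nonzero adjoint orbit. It is attained by the minimal nilpotent orbit [W].

Choose a small $G$-stable lattice $L\subset\mathfrak g$ with $[L,L]\subset p^2L$. The groups $G_n=\exp(p^nL)$, $n\ge0$, are open normal uniform subgroups of $G$. The *level* of a finite-dimensional smooth representation is the least $n$ such that $G_n$ acts trivially.

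For a finitely generated $k[[G]]$-module $M$, let $\delta(M)$ be its canonical, or Gelfand–Kirillov, dimension. For an admissible representation $\pi$, put $\delta(\pi)=\delta(\pi^\vee)$. Thus $\dim\pi^{G_n}$ grows like $p^{n\delta(\pi)}$.

**Theorem A.**

1. *For every $\epsilon>0$ and all sufficiently large $n$, every $k$-representation of $G$ of level $n$ has dimension at least $p^{(r-\epsilon)n}$.*
2. *Every finitely generated $k[[G]]$-module $M$ with $\dim_kM=\infty$ has $\delta(M)\ge r$.*

The bound is sharp for $\mathrm{SL}_n(\mathcal O_F)$, as the locally constant functions on $\mathbb P^{n-1}(F)$ show.

**Theorem B.** *Suppose that $\mathfrak g$ is simple and that $G$ has no nontrivial finite normal subgroup. Assume that $G$ is pro-$p$ or that $k$ is finite. Then every nonzero two-sided ideal of $k[[G]]$ has finite codimension. In particular, every finitely generated infinite-dimensional module is faithful.*

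**Corollary C.**

1. *Let $\mathbf G$ be a split connected reductive group over $F$, not a torus, and let $r$ be attached to its derived group. Let $\pi$ be an admissible $k$-representation of $\mathbf G(F)$ with a central character. If $\pi$ is infinite-dimensional, then $\delta(\pi)\ge r$. If $\delta(\pi)\le r$, then $\pi$ has finite length.*
2. *Let $E/\mathbb Q_p$ be finite. Every infinite-dimensional admissible $E$-Banach representation of $G$ has Gelfand–Kirillov dimension at least $r$. If $\mathfrak g$ is simple and $G$ has no nontrivial finite normal subgroup, then every nonzero two-sided ideal of $\mathcal O_E[[G]][1/p]$ has finite codimension.*
3. *The Krull dimension of $k[[G]]$ is at most $d-r+1$. That of $\mathbb F_p[[\mathrm{SL}_2(\mathcal O_F)]]$ is exactly $2[F:\mathbb Q_p]+1$.*

For example, every irreducible admissible supersingular $\overline{\mathbb F}_p$-representation of $\mathrm{GL}_n(F)$ has $\delta\ge(n-1)[F:\mathbb Q_p]$. Every admissible representation of $\mathrm{GL}_2(F)$ with a central character and $\delta\le[F:\mathbb Q_p]$ has finite length.

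### Previous results

*Dimension.* Ardakov and Wadsley [AW1] proved Bernstein's inequality with coefficients in characteristic zero, for $\mathfrak g$ split over $\mathbb Q_p$ and $p$ odd and very good. This does not give the mod $p$ statement, since modules need not lift.

In characteristic $p$ the best general bound was $\delta\ge2$ for split algebras. It is due to Ardakov [A1] in higher rank over $\mathbb Q_p$, and to Timmins [T] for $F\neq\mathbb Q_p$. Timmins deduced finite length when $\delta=2$, and the Krull dimension for $\mathrm{SL}_2$ over a quadratic field. Our deductions of C(1) and C(3) follow his.

For $\mathrm{GL}_2(F)$ and quaternion units, with $p\ge3$, Zhao [Z] recently proved $\delta=[F:\mathbb Q_p]$ for infinite-dimensional representations with a central character that satisfy a Casimir annihilation condition. This complements Sorgdrager's upper bound [S]. Finite length theorems for $\mathrm{GL}_2$ appear in [BHHMS, DLLM]. Our lower bound and finite length criterion require no annihilation condition.

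*Ideals.* Theorem B answers a question on prime ideals from the survey [AB1]. It was known for $\mathfrak{sl}_2(\mathbb Q_p)$ by Ardakov, Wei and Zhang [AWZ]. The characteristic zero version was studied in [AW2], proved by Mann [M] for split groups of types A and D, and stated as Conjecture 1.1 in [CHMN].

### Method

In characteristic zero, a lower bound like A(1) comes from Clifford theory: one counts the conjugates of a character of the abelian group $G_m/G_{2m}$. In characteristic $p$ this group has no nontrivial characters.

We use instead approximate characters with values in a valued field. They exist by the derived direct summand theorem (§3). The Fargues–Fontaine curve supplies polynomials that separate their conjugates with arbitrarily small relative loss of precision (§4). The count is carried out in §5. The proof of Theorem B (§6) uses a softer form of the same idea and is independent of §§3–5.

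## 2. Linearization

Fix a basis $y_1,\dots,y_d$ of $L$. Let
$$A=k[[L]]=k[[X_1,\dots,X_d]],\qquad X_i=[y_i]-1,$$
be the completed group ring of the *additive* group $L$, with maximal ideal $\mathfrak m$. The adjoint action of $G$ on $A$ is written $a\mapsto{}^ga$.

By the Campbell–Hausdorff formula, $y\mapsto\exp(p^my)$ is a $G$-equivariant surjective homomorphism $L\to G_m/G_{2m}$. Hence every representation $V$ of $G/G_{2m}$ is an $A$-module, and as operators on $V$,
$$g\,a={}^ga\,g.\tag{2.1}$$
If $V$ has level $n\ge3$, take $m=\lceil n/2\rceil$. Then $G_{2m-2}$ acts nontrivially, so
$$X_i^{p^{m-2}}V\ne0\quad\text{for some }i.\tag{2.2}$$

We use the following standard facts; see [AB1, §5] and [T, §2]. The graded ring of $k[[G_0]]$ for the powers of its maximal ideal $\mathfrak n$ is a polynomial ring in $d$ variables, and $\delta(M)=\dim\operatorname{gr}M$. On modules with $\delta\le t$, the multiplicity in dimension $t$ is an additive nonnegative integer, and it vanishes exactly when $\delta<t$.

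**Lemma 2.1.** *Let $M$ be a finitely generated infinite-dimensional $k[[G]]$-module. The coinvariants $V_n=M_{G_n}$ have dimension $O(p^{n\delta(M)})$, and $V_n$ has level $n$ for infinitely many $n$.*

*Proof.* The ideal $\mathfrak n^{dp^n}$ kills $k[G_0/G_n]$, because the $p^n$-th powers of the $d$ variables vanish in its graded ring. This gives the bound. Each $M/\mathfrak n^jM$ is a quotient of some $V_n$, so the dimensions of the $V_n$ are unbounded. If $V_n$ has level $n'$, then $V_n=V_{n'}$. The second assertion follows. ∎

Thus Theorem A(1) implies Theorem A(2).

## 3. Approximate characters

Let $C$ be a complete algebraically closed field of characteristic $p$ with a nontrivial real valuation $v$. Write $\mathfrak o$ for its valuation ring and $\mathfrak m_C$ for the maximal ideal.

A *character* is a continuous homomorphism $\xi:L\to1+\mathfrak m_C$. It is *normalized* if $\min_iv(\xi(y_i)-1)=1$. In that case
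$$v(\xi(y)-1)\ge p^j\qquad(y\in p^jL).\tag{3.1}$$
For $h\in\mathfrak o[X]=\mathfrak o[X_1,\dots,X_d]$, let $h(\xi)$ be its value at $X_i=\xi(y_i)-1$.

Let $\mathcal M$ be the abelian category of $\mathfrak o[X]$-modules that are finitely presented over $\mathfrak o$. Every finitely presented $\mathfrak o$-module is a finite direct sum of cyclic modules. Its minimal number of generators, written $\operatorname{gen}$, is additive on direct sums. It does not increase on passing to quotients or to finitely generated submodules.

For $M\in\mathcal M$, let $H(M,\xi)$ be the total Koszul homology of the operators $X_i-X_i(\xi)$ on $M$. A polynomial $h$ acts on it by the scalar $h(\xi)$. Define
$$s(M,\xi)\in[0,\infty]$$
to be the valuation of a generator of the annihilator of $H(M,\xi)$ in $\mathfrak o$. It measures the precision to which $\xi$ occurs in $M$.

Suppose that $k\subset\mathfrak o$ and that $V$ is an $A$-module of finite length. Put $V_{\mathfrak o}=V\otimes_k\mathfrak o$, and let $\mathfrak o_\xi$ be $\mathfrak o$ regarded as an $A$-algebra through $\xi$. Since $A$ is flat over $k[X]$ and $V\otimes_{k[X]}A=V$, we have
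$$H(V_{\mathfrak o},\xi)=\operatorname{Tor}^{k[X]}_*(V,\mathfrak o_\xi)=\operatorname{Tor}^A_*(V,\mathfrak o_\xi).$$
If $V$ is a representation of $G/G_{2m}$, then by (2.1) it is isomorphic as an $A$-module to its twist by any $g\in G$. Therefore
$$s(V_{\mathfrak o},\xi\circ\operatorname{Ad}g)=s(V_{\mathfrak o},\xi).\tag{3.2}$$

The next proposition is a Briançon–Skoda type statement, uniform in the size of $V$. It rests on Bhatt's theorem [B, Theorem 1.4], combined with Hochster's direct summand theorem:

> If $A$ is a regular Noetherian $\mathbb F_p$-algebra and $Y\to\operatorname{Spec}A$ is proper and surjective, then $A\to R\Gamma(Y,\mathcal O_Y)$ splits in $D(A)$.

Ma, McDonald, R.G. and Schwede have used such splittings to prove Briançon–Skoda theorems for ideals.

**Proposition 3.1.** *Let $V$ be an $A$-module of finite length with $X_i^{(d+1)N}V\ne0$ for some $i$ and some integer $N\geq 1$. Then there are a field $C$ as above, with $k\subset\mathfrak o$, and a normalized character $\xi$ such that $s(V_{\mathfrak o},\xi)\ge N$.*

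*Proof.* Put $x=X_i^N$. Let $P_\bullet\to V$ be a finite free resolution of length at most $d$. Blow up the product of all nonzero ideals of minors of its differentials, and let $Y$ be the normalization. Since $A$ is excellent, $Y$ is proper and birational over $\operatorname{Spec}A$.

Over each local ring $B$ of $Y$, every differential can be diagonalized. Indeed, the ideal of its entries is principal, so one entry divides all the others. Clear the row and column of that entry. The remaining block again has principal ideals of minors, and we repeat.

The complex is generically exact, so each homology module of $P_\bullet\otimes B$ is the torsion submodule of the cokernel of a differential. It is therefore a direct sum of modules $B/(b)$ with $b\neq0$. As $B$ is normal, $x$ kills this homology if it does so at every prime of height one.

Suppose that $x$ kills the homology of $P_\bullet\otimes\mathcal O_Y$ at all points of codimension one. Then it kills all the homology sheaves, of which there are at most $d+1$. By the hypercohomology spectral sequence, $x^{d+1}$ kills
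$$H^0\big(P_\bullet\otimes_AR\Gamma(Y,\mathcal O_Y)\big).$$
By Bhatt's theorem, $V$ is a direct summand of this module. This contradicts the hypothesis.

Hence there is a discrete valuation ring $D=\mathcal O_{Y,y}$ such that $x$ does not kill $\operatorname{Tor}^A_*(V,D)$. The map $A\to D$ is injective. It is local because $V$ is supported at $\mathfrak m$. Normalize the valuation by $\min_jv(X_j)=1$, and let $C$ be a completed algebraic closure of $\operatorname{Frac}\widehat D$. Since $\mathfrak o$ is faithfully flat over $D$ and $v(x)\ge N$, the resulting character has the required property. ∎

The following lemma replaces the decomposition into eigenspaces.

**Lemma 3.2.** *Let $M\in\mathcal M$ and $h\in\mathfrak o[X]$. Let $\lambda_1,\dots,\lambda_q\in\mathfrak o$, with $q\ge2$, satisfy $v(\lambda_i-\lambda_j)\le c$ for $i\ne j$. Then there are an index $i$ and a module $M'\in\mathcal M$ such that $\operatorname{gen}M'\le\frac2q\operatorname{gen}M$ and, for every character $\xi$,*
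$$s(M',\xi)\ge\tfrac12\min\{s(M,\xi),\,v(h(\xi)-\lambda_i)\}-qc.$$

*Proof.* Let $K_i$ and $Q_i$ be the kernel and cokernel of $h-\lambda_i$ on $M$. The polynomial $\prod_{j\ne i}(h-\lambda_j)$ acts on $K_i$ and $Q_i$ by $b_i=\prod_{j\ne i}(\lambda_i-\lambda_j)$, and it kills $K_j$ and $Q_j$ for $j\ne i$.

Let $b$ be a $b_i$ of largest valuation, so that $v(b)\le qc$. Then $b$ kills the kernel of $\bigoplus K_i\to M$ and the cokernel of $M\to\bigoplus Q_i$. Thus $\bigoplus bK_i$ and $\bigoplus bQ_i$ are both subquotients of $M$. For some $i$, the module $M'=b(K_i\oplus Q_i)$ therefore satisfies the bound on generators.

Put $N=K_i\oplus Q_i$. Let $\mathbb H$ be the total Koszul hyperhomology at $\xi$ of the two-term complex $M\xrightarrow{h-\lambda_i}M$. There is an exact sequence
$$H(K_i,\xi)\to\mathbb H\to H(Q_i,\xi),$$
and there is an injection
$$H(M,\xi)/(h(\xi)-\lambda_i)H(M,\xi)\hookrightarrow\mathbb H.$$
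Since $H(M,\xi)$ is a direct sum of cyclic modules, these give
$$\min\{s(M,\xi),v(h(\xi)-\lambda_i)\}\le2s(N,\xi).$$
Finally $N/M'$ is killed by $b$, so $s(N,\xi)\le s(M',\xi)+v(b)$. ∎

## 4. Interpolation and the Fargues–Fontaine curve

Let $\mathcal X$ be the Fargues–Fontaine curve of $C$ over $\mathbb Q_p$. As a scheme it is integral, regular, Noetherian and one-dimensional, and its closed points correspond to untilts of $C$ up to Frobenius [FF]. We identify its vector bundles with those on the adic curve.

For an affinoid perfectoid $S=\operatorname{Spa}(R,R^+)$ over $C$, let $\mathcal X_S$ be the relative curve. We use three results.

**(F1)** Functorially in $S$, one has $H^0(\mathcal X_S,\mathcal O)=C^0(|S|,\mathbb Q_p)$, and $\log[\,\cdot\,]$ is a $\mathbb Q_p$-linear isomorphism $1+R^{\circ\circ}\to H^0(\mathcal X_S,\mathcal O(1))$ [FS, II.2.2, II.2.5].

**(F2)** A closed point with residue field $C^\sharp$ pulls back to the closed Cartier divisor $S^\sharp\subset\mathcal X_S$, where $S^\sharp$ is the untilt of $S$ over $C^\sharp$ [FS, II.1.18].

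**(F3)** The vanishing locus of a function on $S^\sharp$ is represented, on perfectoid spaces, by an affinoid perfectoid. If $\operatorname{Spa}(R_1,R_1^+)\to S$ is its tilt, then the cokernel of $R^+\to R_1^+$ is killed by $\mathfrak m_C$. This is due to Bhatt and Scholze [BS, 7.4, 7.5]; see [FS, II.0.2].

**Proposition 4.1.** *Let $Q=(Q_{ij})$ be an $a\times a$ matrix over $C$ with $v(Q_{ij}-1)\ge1$ for all $i,j$. Suppose that the matrix of sections $\log[Q_{ij}]$ defines an injective map*
$$\log[Q]:\mathcal O_{\mathcal X}^a\to\mathcal O_{\mathcal X}(1)^a.$$
*For $u\in\mathbb Z_p^a$, put $T(u)=\big(\prod_jQ_{ij}^{u_j}-1\big)_i$. Let $f:\mathbb Z_p^a\to\mathfrak o$ be locally constant, and let $\eta>0$.*

*Then there are $\tau\in C$ with $0<v(\tau)<\eta$, and a polynomial $\Phi$ in $T_1^{1/p^\infty},\dots,T_a^{1/p^\infty}$ with coefficients in $\mathfrak m_C$, such that*
$$v\big(\Phi(T(u))-\tau f(u)\big)>1\qquad\text{for all }u\in\mathbb Z_p^a.$$

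*Proof.* Choose $\varpi\in C$ whose valuation $\theta$ satisfies $0<\theta<\min(1/2,\eta/3)$. Let $S_0$ be the perfectoid polydisc with
$$R_0^+=\mathfrak o\big\langle(T_1/\varpi)^{1/p^\infty},\dots,(T_a/\varpi)^{1/p^\infty}\big\rangle.$$
It contains the points $T(u)$. On $\mathcal X_{S_0}$ we have the section $\sigma=(\log[1+T_i])_i$ of $\mathcal O(1)^a$.

The cokernel of $\log[Q]$ has length $a$. Choose a chain of vector bundles
$$\mathcal O(1)^a=\mathcal E_0\supset\mathcal E_1\supset\dots\supset\mathcal E_a=\log[Q]\,\mathcal O^a$$
with successive quotients of length one. By (F2), for each $S$ there are exact sequences
$$0\to\mathcal E_{i+1}|_{\mathcal X_S}\to\mathcal E_i|_{\mathcal X_S}\to\mathcal O_{S^{\sharp}}\to0,$$
where the untilt depends on $i$. So a section of $\mathcal E_i$ lies in $\mathcal E_{i+1}$ exactly when a certain function on $S^\sharp$ vanishes.

Applying (F3) $a$ times, we obtain an affinoid perfectoid $S_a\to S_0$ representing the condition that $\sigma$ lie in $\mathcal E_a$. The cokernel of $R_0^+\to R_a^+$ is killed by $\mathfrak m_C$.

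By (F1), on $S_a$ we have $\sigma=\log[Q]\,\tilde u$ for a continuous map $\tilde u:|S_a|\to\mathbb Q_p^a$. Each point $T(u)$ lies in $S_a$, and $\tilde u$ takes the value $u$ there. Extend $f$ by zero to $\mathbb Q_p^a$. Then $f\circ\tilde u$ is locally constant, so it is an element of $R_a^+$. Lift $\varpi\cdot(f\circ\tilde u)$ to
$$\Psi=\sum_\nu c_\nu T^\nu\in R_0^+,\qquad\nu\in\mathbb Z[1/p]_{\ge0}^a.$$
Then $\Psi(T(u))=\varpi f(u)$. The numbers $v(c_\nu)+\theta|\nu|$ are nonnegative and tend to infinity.

At $T(u)$, the term $c_\nu T^\nu$ has valuation at least $v(c_\nu)+|\nu|$. This exceeds $1$ for all $\nu$ with $|\nu|\ge2$, and for all but finitely many other $\nu$. Discard these terms. The remaining coefficients have valuation greater than $-2\theta$. Let $\Phi$ be $\varpi^2$ times the remaining sum, and let $\tau=\varpi^3$. ∎

**Lemma 4.2.** *Let $\xi$ be a normalized character. There are subsets $I,J\subset\{1,\dots,d\}$ of size $2r$ such that $Q=(\xi([y_j,y_i]))_{i\in I,j\in J}$ satisfies the hypotheses of Proposition 4.1.*

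*Proof.* Let $\mathcal K$ be the function field of $\mathcal X$. Trivializing $\mathcal O(1)$ at the generic point turns $\log[\xi]$ into a nonzero linear form $\lambda$ on $\mathfrak g_{\mathcal K}=\mathfrak g\otimes_{\mathbb Q_p}\mathcal K$. It suffices to show that the bilinear form $\lambda([x,y])$ has rank at least $2r$. If $\lambda$ corresponds to $z\ne0$ under the Killing form, this rank is $\dim_{\mathcal K}[z,\mathfrak g_{\mathcal K}]$.

Since $\mathcal X$ is normal and $H^0(\mathcal X,\mathcal O)=\mathbb Q_p$, the field $\mathbb Q_p$ is algebraically closed in $\mathcal K$. Hence $\mathcal K_i=F_i\otimes_{\mathbb Q_p}\mathcal K$ is a field, and $\mathfrak g_i\otimes_{\mathbb Q_p}\mathcal K$ is absolutely simple over it. Choose $i$ such that the component $z_i$ is nonzero. Then $\operatorname{ad}z_i$ has rank at least $2h_i^\vee-2$ over $\mathcal K_i$. Its rank over $\mathcal K$ is therefore at least $[F_i:\mathbb Q_p](2h_i^\vee-2)\geq 2r$. ∎

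## 5. Proof of Theorem A

By Lemma 2.1 it suffices to prove (1). Suppose that for infinitely many $n$ there is a representation $V_n$ of level $n$ with
$$\dim V_n<p^{(r-\epsilon)n}.\tag{5.1}$$
Fix $j\geq 1$ so large that
$$\frac{2rj-1}{2(j+3)}>r-\epsilon,\tag{5.2}$$
and put $q=p^{2rj}$.

By (2.2), Proposition 3.1 and (3.2), for large $n$ in our set there are fields $C_n$ and normalized characters $\xi_n$ such that
$$s(V_n\otimes\mathfrak o_n,\ \xi_n\circ\operatorname{Ad}g)\ge N_n:=\left\lfloor\frac{p^{\lceil n/2\rceil-2}}{d+1}\right\rfloor\qquad(g\in G).\tag{5.3}$$

### Step 1. Interpolation with constants independent of $n$

Choose embeddings $\overline{\mathbb F}_p\subset C_n$ and a nonprincipal ultrafilter on our set of $n$. Let $C$ be the metric ultraproduct of the $C_n$. It consists of the sequences with valuations bounded below, modulo those whose valuations tend to infinity along the ultrafilter. It is a complete algebraically closed valued field. By (3.1), the $\xi_n$ define a normalized character with values in $C$.

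Apply Lemma 4.2 to this character, and let $L'$ be the $\mathbb Z_p$-span of the $y_i$ with $i\in J$. Then $L'/p^jL'$ has $q$ elements. Apply Proposition 4.1 with $\eta=1/(4q)$ to an injective function $L'/p^jL'\to\overline{\mathbb F}_p$. Raise the resulting approximation to a power $\rho=p^{\ell_0}$ that clears all denominators in the exponents. The $\rho$-th power of our function is again an injection $f:L'/p^jL'\to\overline{\mathbb F}_p$.

Now represent the finitely many coefficients by sequences. For infinitely many $n$ we obtain $\Phi_n\in\mathfrak o_n[T_i:i\in I]$ and $\tau_n\in\mathfrak o_n$ with $v(\tau_n)\le\rho/(4q)$ and
$$v\Big(\Phi_n\big((\xi_n([u,y_i])-1)_{i\in I}\big)-\tau_nf(u)\Big)\ge\rho\qquad(u\in L').\tag{5.4}$$
Only finitely many inequalities have to be transferred here, because by (3.1) the condition (5.4) depends only on $u$ modulo $p^{\max(j,\ell_0)}L'$. All of them are strict in the ultraproduct.

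The number $\rho$ is independent of $n$. Fix a large $n$ satisfying (5.4), and drop it from the notation.

### Step 2. Repeated splitting

For $x\in p^{\ell_0}L'$ put $\xi_x=\xi\circ e^{\operatorname{ad}x}$. Put $\sigma_t=N/(4p)^t$. We construct modules $M_t\in\mathcal M$ and cosets
$$B_t=x_t+p^{\ell_0+tj}L'\subset p^{\ell_0}L'$$
such that
$$\operatorname{gen}M_t\le(2/q)^t\dim V,\qquad s(M_t,\xi_x)\ge\sigma_t\quad(x\in B_t).\tag{5.5}$$
By (5.3) we may start with $M_0=V_{\mathfrak o}$ and $x_0=0$.

Suppose that $M_t$ and $B_t$ are given, and put $\ell=\ell_0+tj$. We show that the construction continues provided that
$$\sigma_t\ge\rho p^\ell.\tag{5.6}$$
Choose an integer $w\ge\ell$ with $\sigma_t/p<\rho p^w\le\sigma_t$.

Let $x=x_t+p^\ell u$ with $u\in L'$. Expanding the exponentials gives
$$e^{\operatorname{ad}x}-e^{\operatorname{ad}x_t}\equiv p^\ell\operatorname{ad}u\pmod{p^{\ell+\ell_0}\operatorname{End}L}.$$
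The factorials cause no loss, since $\operatorname{ad}L\subset p^2\operatorname{End}L$. By (3.1), it follows that
$$\frac{\xi_x(y_i)}{\xi_{x_t}(y_i)}=\zeta_i^{p^\ell}\qquad\text{with}\quad v\big(\zeta_i-\xi([u,y_i])\big)\ge\rho.$$

As $w\ge\ell$, there is a polynomial $\Theta$ over $\mathfrak o$ with $\Phi(T)^{p^w}=\Theta((T_i^{p^\ell})_i)$. Define
$$h=\Theta\left(\Big(\frac{1+X_i}{\xi_{x_t}(y_i)}-1\Big)_{i\in I}\right)\in\mathfrak o[X],\qquad\lambda_u=(\tau f(u))^{p^w}.$$
Then $h(\xi_x)=\Phi((\zeta_i-1)_i)^{p^w}$, so (5.4) gives
$$v(h(\xi_x)-\lambda_u)\ge\rho p^w.$$
The $q$ elements $\lambda_u$, for $u\in L'/p^jL'$, have pairwise differences of valuation $p^wv(\tau)\le\rho p^w/(4q)$.

Lemma 3.2 now provides a class $u_0+p^jL'$ and a module $M_{t+1}$ with $\operatorname{gen}M_{t+1}\le(2/q)\operatorname{gen}M_t$. For every $x$ in $B_{t+1}=x_t+p^\ell u_0+p^{\ell+j}L'$, it satisfies
$$s(M_{t+1},\xi_x)\ge\frac{\rho p^w}2-\frac{\rho p^w}4\ge\sigma_{t+1}.$$
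This is (5.5) for $t+1$.

### Step 3. Counting

Since $4\le p^2$, condition (5.6) holds whenever $p^{t(j+3)}\le N/\rho^2$. So $M_t$ exists for
$$t=\left\lfloor\frac{\log_p(N/\rho^2)}{j+3}\right\rfloor=\frac n{2(j+3)}+O(1),$$
where the implied constant is independent of $n$. It is nonzero because $\sigma_t>0$. By (5.5),
$$\log_p\dim V_n\ge t\log_p(q/2)\ge\frac{2rj-1}{2(j+3)}\,n-O(1).$$
For large $n$ this contradicts (5.1) and (5.2). ∎

## 6. Proof of Theorem B

Assume first that $G$ is pro-$p$. Let $\mathcal I\subset k[[G]]$ be a two-sided ideal of infinite codimension. We must show that $\mathcal I=0$. As in Ardakov's work on nilpotent groups [A2], we combine valuations with polynomial approximation of functions on $G$.

Regard elements of $k[[G]]$ as $k$-valued measures. Call a closed subgroup $H\subset G$ *good* if $\mathcal I$ kills $k[G/U]$ for every open subgroup $U\supset H$. Since $\mathcal I$ is two-sided, this is equivalent to $\mu(U)=0$ for all such $U$ and all $\mu\in\mathcal I$. It suffices to show that the trivial subgroup is good.

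A *test sequence* is a family of finite-dimensional representations $V_m$ of $G/G_{2m}$ killed by $\mathcal I$, indexed by an infinite set of integers $m$. Each $V_m$ is an $A$-module as in §2.

A *seminorm* is an ultrametric submultiplicative function $|\cdot|:A\to[0,1]$ with $|0|=0$ and $|1|=1$. It is *compatible* with a test sequence if, for all $a,a_1,\dots,a_s\in A$,
$$aV_m\subset\sum_ia_iV_m\ \text{ for all large }m\quad\Longrightarrow\quad|a|\le\max_i|a_i|.$$

For a subspace $\mathfrak k\subset\mathfrak g$, let
$$H(\mathfrak k)=\{g\in G:(\operatorname{Ad}g-1)\mathfrak g\subset\mathfrak k\}.$$
This is the stabilizer of the projection $\mathfrak g\to\mathfrak g/\mathfrak k$, so it is a closed subgroup.

**Lemma 6.1.** *Let $|\cdot|$ be a multiplicative seminorm with all $|X_i|<1$, compatible with some test sequence. Let $\mathfrak k$ be the $\mathbb Q_p$-span of $\{y\in L:|[y]-1|=0\}$. Then $H(\mathfrak k)$ is good.*

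*Proof.* Let $K$ be the valued fraction field of $A/\{a:|a|=0\}$, and let $\xi:A\to K$ be the natural continuous map. The kernel of $L\to K^\times$ is closed, and $K^\times$ has no $p$-torsion, so this kernel is $L\cap\mathfrak k$. Consequently the fibres of the continuous map
$$z:G\to K^d,\qquad z(g)=(\xi({}^gX_i))_i,$$
are the cosets $H(\mathfrak k)g$.

Let $U\supset H(\mathfrak k)$ be an open subgroup. Its characteristic function $1_U$ descends to a continuous function on the compact set $z(G)$. By the nonarchimedean Stone–Weierstrass theorem [K], some polynomial over $K$ approximates it with error less than $1$. Clearing denominators, we obtain $\Delta\in A$ with $|\Delta|\ne0$ and finitely many $b_\nu\in A$ such that
$$\varepsilon(g):=\sum_\nu b_\nu\,{}^g(X^\nu)-1_U(g)\Delta$$
lies, for every $g\in G$, in the ideal $\mathfrak e=\{a\in A:|a|<|\Delta|\}$.

Suppose that $\mu\in\mathcal I$ has $\mu(U)\ne0$. Take $m$ with $G_{2m}\subset U$, and write the image of $\mu$ in $k[G/G_{2m}]$ as $\sum_g\mu_gg$, using coset representatives. Since $\mu$ kills $V_m$, (2.1) gives the following identity of operators on $V_m$:
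$$0=\sum_\nu b_\nu\,\mu\,X^\nu=\Delta\sum_{g\in U}\mu_gg+\sum_g\mu_g\,\varepsilon(g)\,g.$$
The element $\sum_{g\in U}\mu_gg$ has augmentation $\mu(U)\ne0$. It is a unit, because $G/G_{2m}$ is a $p$-group. Hence $\Delta V_m\subset\mathfrak eV_m$ for all large $m$. But $\mathfrak e$ is generated by finitely many elements, each of seminorm less than $|\Delta|$. This contradicts compatibility. ∎

**Lemma 6.2.** *There is a proper subspace $\mathfrak k\subsetneq\mathfrak g$ such that $H(\mathfrak k)$ is good.*

*Proof.* Apply Lemma 2.1 and (2.2) to $k[[G]]/\mathcal I$. This gives a test sequence with $\mathfrak m^{p^{m-2}}V_m\ne0$. The formula
$$\|a\|=\limsup_m\ \inf\{2^{-n}:n\ge0,\ aV_m\subset\mathfrak m^nV_m\}$$
defines a compatible seminorm with $\|X_i\|\le1/2$. Since $\mathfrak m^{dn}\subset(X_1^n,\dots,X_d^n)$, Nakayama's lemma gives $\max_i\|X_i^n\|\ge2^{-dn}$.

We make this seminorm multiplicative by the argument that proves the nonemptiness of the Berkovich spectrum, checking that compatibility survives.

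The spectral seminorm $|a|_{\rm sp}=\lim\|a^n\|^{1/n}$ is power-multiplicative. It is also compatible. Indeed, $aV_m\subset(a_1,\dots,a_s)V_m$ implies $a^nV_m\subset(a_1,\dots,a_s)^nV_m$, and hence $\|a^n\|=O(c^n)$ for every $c>\max|a_i|_{\rm sp}$. Moreover, some $X=X_i$ has $\gamma:=|X|_{\rm sp}>0$.

Consider the compatible power-multiplicative seminorms that are bounded by $|\cdot|_{\rm sp}$ and take the value $\gamma$ at $X$. This set is closed under infima of chains, so it has a minimal element $|\cdot|$. For $b$ with $|b|\ne0$, form the decreasing limit
$$|a|_b=\lim_n|ab^n|/|b|^n.$$
This is a power-multiplicative seminorm bounded by $|\cdot|$, and $|ab|_b=|a|_b|b|$. It is compatible, as one sees by multiplying the defining inclusions by $b^n$.

Since $|X|_X=\gamma$, minimality gives $|\cdot|_X=|\cdot|$. Thus $|aX|=\gamma|a|$ for all $a$. It follows that $|X|_b=\gamma$ for every $b$ with $|b|\neq0$, and minimality gives $|\cdot|_b=|\cdot|$. So $|\cdot|$ is multiplicative.

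Apply Lemma 6.1. Since $|X_i|\ne0$, we have $y_i\notin\mathfrak k$. ∎

**Lemma 6.3.** *If $H$ is good and has Lie algebra $\mathfrak h$, then $H(\mathfrak h)$ is good.*

*Proof.* The representations $V_m=k[G/HG_{2m}]$ form a test sequence. Put $\bar L=L/(L\cap\mathfrak h)$, and let $\bar A=k[[\bar L]]$. This is a power series ring; write $\bar{\mathfrak m}$ for its maximal ideal.

For large $m$ we have $H\cap G_m=\exp(p^m(L\cap\mathfrak h))$. The $G_m$-orbit of the identity coset then spans an $A$-module direct summand of $V_m$ isomorphic to $k[\bar L/p^m\bar L]$. Hence an inclusion $aV_m\subset\sum a_iV_m$ implies
$$\bar a\in(\bar a_1,\dots,\bar a_s)+\bar{\mathfrak m}^{p^m}.$$
So the multiplicative seminorm $|a|=2^{-\operatorname{ord}_{\bar{\mathfrak m}}(\bar a)}$ is compatible. The subspace attached to it in Lemma 6.1 is $\mathfrak h$. ∎

*End of the proof.* For a subspace $\mathfrak k$, put $\mathfrak k'=\{x\in\mathfrak g:[x,\mathfrak g]\subset\mathfrak k\}$. This operation preserves inclusions, and $\operatorname{Lie}H(\mathfrak k)\subset\mathfrak k'$.

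Since $[\mathfrak g,\mathfrak g]=\mathfrak g$, Lemma 6.2 gives a good subgroup $H_0$ whose Lie algebra is proper. By Lemma 6.3, all the groups $H_{n+1}=H(\operatorname{Lie}H_n)$ are good.

Let $\mathfrak p$ be a maximal proper subalgebra containing $\operatorname{Lie}H_0$. It is nonzero and is not an ideal, so it is its own normalizer. Therefore
$$\mathfrak p\supset\mathfrak p'\supset\mathfrak p''\supset\cdots.$$
This chain stabilizes at a proper ideal of $\mathfrak g$, which must be zero. By induction $\operatorname{Lie}H_n\subset\mathfrak p^{(n)}$, so $\operatorname{Lie}H_n=0$ for large $n$. Then $H_{n+1}=\ker\operatorname{Ad}$ is a finite normal subgroup, hence trivial. This proves the theorem for pro-$p$ groups.

Now let $k$ be finite and $G$ not necessarily pro-$p$. The Noetherian ring $\Omega=k[[G]]$ is prime, because $G$ has no nontrivial finite normal subgroup [AB2, Theorem A]. A nonzero ideal $\mathcal I$ therefore contains a regular element $c$. The module $\Omega/\Omega c$ has rank zero over the Noetherian domain $\Omega_0=k[[G_0]]$, so $\mathcal I\cap\Omega_0\ne0$. By the pro-$p$ case, $\mathcal I\cap\Omega_0$ has finite codimension in $\Omega_0$. Since $\Omega$ is finite over $\Omega_0$, the ideal $\mathcal I$ has finite codimension. ∎

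## 7. Proof of Corollary C

**(1)** Let $G^+\subset\mathbf G(F)$ be the subgroup generated by the root subgroups. It is open in $\mathbf G^{\rm der}(F)$. Choose a compact open subgroup $G\subset G^+$. Because $\pi$ has a central character, its restriction to $G$ is admissible and has the same $\delta$. The lower bound now follows from Theorem A.

Suppose that $\delta(\pi)\le r$. Descending chains of subrepresentations terminate because $\pi^\vee$ is Noetherian. In an ascending chain $(\pi_i)$, the multiplicities in dimension $r$ are constant from some index $i_0$ on. By Theorem A, each $\pi_i/\pi_{i_0}$ with $i\geq i_0$ is finite-dimensional.

The kernel of a finite-dimensional smooth representation of $\mathbf G(F)$ is open and normal. Conjugating by the split torus shows that it contains every root subgroup. Thus every $\pi_i/\pi_{i_0}$ lies in the finite-dimensional space $(\pi/\pi_{i_0})^G$, and the chain terminates.

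**(2)** The Gelfand–Kirillov dimension of an admissible Banach representation is that of the reduction of a $G$-stable unit ball. The reduction is infinite-dimensional if the representation is, so Theorem A applies.

Let $\mathcal J$ be a nonzero ideal of $\mathcal O_E[[G]][1/p]$. Its intersection $\mathcal J_0$ with $\mathcal O_E[[G]]$ is saturated, so it has nonzero reduction modulo a uniformizer. By Theorem B and the topological Nakayama lemma, $\mathcal O_E[[G]]/\mathcal J_0$ is finitely generated over $\mathcal O_E$. Hence $\mathcal J$ has finite codimension.

**(3)** We show by induction on $t\ge r-1$ that $\delta(M)\le t$ implies $\operatorname{Kdim}M\le t-r+1$. For $t=r-1$ this is Theorem A. For $t\geq r$, additivity of multiplicities shows that all but finitely many factors in a descending chain of submodules have $\delta\le t-1$. This gives the induction step. Taking $M=k[[G]]$ gives the upper bound.

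By [A1], the Krull dimension of $\mathbb F_p[[G]]$ is at least the length of any chain of subalgebras of $\mathfrak g$. For $\mathfrak{sl}_2(F)$, a chain through a Borel subalgebra and its nilradical can be refined to length $2[F:\mathbb Q_p]+1$. This equals $d-r+1$. ∎
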